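\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\renewcommand{\thethm}{\thesection.\Alph{thm}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{remnonum}{Remark}

\newcommand{\tdef}{\operatorname{def}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}

\begin{document}

\title[A Barth inequality and manifolds with small dual]{A Barth
inequality and the classification of high dimensional manifolds with
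small dual}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an inequality that bounds the primitive Betti numbers of a
projective manifold, multiplied by its degree, by Chern numbers of the
double point loci of its general projections. It contains Barth's
theorem and remains effective outside Barth's range. We apply it to the
classification of manifolds with small dual. A non-linear manifold of
large dimension with $b_2=1$ and defect at least two, which is either
conic-connected or cut out by quadrics, is shown to be a Grassmannian
$Gr(2l+1,2)$.
\end{abstract}

\maketitle

\section{Introduction and summary of the main results} \label{S:intro}

Let $X\subset\PP^N$ be a complex projective manifold and $X^*$ the
variety of its tangent hyperplanes. The \emph{defect} of $X$ is
$\tdef(X)=\codim X^*-1$, and $X$ is said to have \emph{small dual} when
this number is positive. Beltrametti, Fania and Sommese~\cite{BFS}
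reduced the classification of these manifolds to the case $b_2(X)=1$.
In that case, apart from linear spaces and up to isomorphic projection,
only the following examples are known:
\begin{enumerate}
\item the Grassmannians $Gr(2l+1,2)$ of $2$-planes in $\CC^{2l+1}$,
  which have defect $2$, and their smooth hyperplane sections;
\item the spinor tenfold, which has defect $4$, and its smooth linear
  sections of codimension at most $3$.
\end{enumerate}
The central problem of the subject is whether this list is complete.
See~\cite{BS} and~\cite[\S4]{IR2} for conjectures to this effect.

Many properties of these examples are known to hold in general.
Ein~\cite{E1,E2} computed the first Chern class and bounded the defect
in terms of the dimension. Biran and Jerby~\cite{BJ} proved that the
hyperplane class is a unit in the quantum cohomology of a hyperplane
section, and deduced a periodicity of Betti numbers. Using their
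theorem, Fedorov~\cite{Fe} has recently shown that $\dim X\le
3\codim X-3$. He also completed the classification of manifolds with
smooth dual. These classification results concern small dimension or
codimension, or a defect that is large compared with one of them. The
Grassmannians with large $l$ lie outside all of these ranges, and their
duals are singular.

Our main result concerns the range where the Grassmannians live. Recall
that $X$ is \emph{conic-connected} if two general points of $X$ lie on
a conic in $X$.

\begin{mainthm} \label{mt:class}
Let $X\subset\PP^N$ be a non-linear projective manifold with
$b_2(X)=1$, $\tdef(X)\ge2$ and $\dim X\ge12000$. Assume that at least
one of the following holds:
\begin{enumerate}
\item[(a)] $X$ is conic-connected.
\item[(b)] On a general line through a general point of $X$, the normal
  bundle $N_{X/\PP^N}$ is a sum of copies of $\OO(1)$ and $\OO(2)$.
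\end{enumerate}
Then $X\cong Gr(2l+1,2)$ for some $l$, and $\OO_X(1)$ is the Pl\"ucker
bundle.
\end{mainthm}

Condition~(b) holds whenever $X$ is a scheme theoretic intersection of
quadrics, because then both $N_{X/\PP^N}(-1)$ and $N^*_{X/\PP^N}(2)$
are globally generated. All known examples satisfy both~(a) and~(b). We
have not tried to optimize the constant. Since Fano manifolds of a given
dimension form a bounded family~\cite{KMM}, we obtain:

\begin{maincor}
Apart from linear spaces and the Grassmannians $Gr(2l+1,2)$, there are
only finitely many deformation types of manifolds with $b_2=1$ and
defect at least $2$ that satisfy \textup{(a)} or \textup{(b)}.
\end{maincor}

\begin{remnonum}
According to the literature, (b) is automatic. Ionescu and
Russo~\cite[Proposition~3.2]{IR2} state it under the assumption
$\tdef(X)\ge\dim X-2\codim X+2$, and Fedorov~\cite[Theorem~A]{Fe} proves
that this inequality always holds. With these two statements,
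Theorem~\ref{mt:class} and its corollary hold without (a) or (b). We
keep the hypothesis because we could not justify one step in the proof
of that proposition, namely that a component of the incidence variety
which dominates the space of lines also dominates the space of tangent
hyperplanes. Our proofs do not use the proposition.
\end{remnonum}

The main tool is a general theorem on the topology of projective
manifolds. Let $Y\subset\PP^M$ be a connected manifold of dimension
$p$. A general linear projection $Y\to\PP^{2p-i}$ has a double point
manifold $D_i$, which parametrizes ordered pairs of points of $Y$,
possibly infinitely near, with the same image (see~\S\ref{S:barth}). It
is empty or of dimension $i$. Let $p_1:D_i\to Y$ be the first point of
the pair.

\begin{mainthm} \label{mt:barth}
For every $1\le i\le p/2$,
$$\deg(Y)\,\bigl(b_i(Y)-b_{i-2}(Y)\bigr)\;\le\;
2\int_{D_i}p_1^*\,c_i\bigl(\Omega_Y(2)\bigr).$$
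\end{mainthm}

If $i\le2p-M$ then $D_i=\emptyset$, and we recover Barth's
theorem~\cite{Ba}. For larger $i$ the inequality still forces
$b_i=b_{i-2}$, provided that the degree of $Y$ is large compared with
its double locus. Hartshorne~\cite{Ha} derived Barth's theorem from the
hard Lefschetz theorem. Theorem~\ref{mt:barth} comes in a similar way
from the Hodge--Riemann relations.

To prove Theorem~\ref{mt:class} we reduce to $\tdef(X)=2$ and apply
Theorem~\ref{mt:barth} to the manifold $Y\subset\PP(T_xX)$ of lines
through a general point. Its dimension is about half of the ambient
one, so Barth's theorem says nothing about $H^4(Y)$. However, unless $X$
is a Grassmannian, the degree of $Y$ is exponential in $\dim X$, whereas
in the decisive cases the degree of $D_4$ is polynomial. Hence
$H^4(Y;\QQ)=\QQ$. This contradicts a Chern class computation on a
surface in $Y$ coming from a pencil of tangent hyperplanes.

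The theorem does not cover defect one or small dimensions. We return to
these cases in~\S\ref{S:discussion}.

\subsubsection*{Organization of the paper}
In~\S\ref{S:basic} we collect facts on manifolds with small dual and
their lines. Theorem~\ref{mt:barth} is proved in~\S\ref{S:barth}, which
can be read independently. In~\S\ref{S:conormal} we derive two
identities from the small dual condition, and in~\S\ref{S:degree} we
estimate the degrees of $Y$ and $D_i$. Theorem~\ref{mt:class} is proved
in~\S\ref{S:proof}.

\section{Basic results on manifolds with small dual and their lines}
\label{S:basic}

We write $h$ for hyperplane classes, $SZ$ for the secant variety of
$Z$, and $\widehat T_zZ$ for the affine cone over the embedded tangent
space. Projective bundles parametrize lines. A manifold $Z$ projects
isomorphically into $\PP^s$ with $s=\dim SZ$. The Barth--Larsen
theorem~\cite{La} therefore gives
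\begin{equation} \label{eq:BL}
H^i(Z;\ZZ)=H^i(\PP^s;\ZZ)\qquad\text{for } i\le2\dim Z-\dim SZ.
\end{equation}

Let $X\subset\PP^N$ be non-linear and non-degenerate, with $b_2(X)=1$,
$\dim X=n$ and $\tdef(X)=k>0$. Then $X$ is not a hypersurface. By the
results of Landman and Ein~\cite{E1,E2},
$$n=2m+k,\qquad \Pic X=\ZZ h,\qquad c_1(X)=(m+k+1)h,\qquad m>n/4,$$
and a general hyperplane section of $X$ has defect $k-1$.

Fix a general point $x\in X$ and put $V=T_xX$. The lines of $X$ through
$x$ form a smooth, irreducible and non-degenerate subvariety
$Y\subset\PP V$ of codimension $m$ (see~\cite{Hw} or
\cite[Theorem~2.1]{IR2}). Put $p=\dim Y=m+k-1$ and
$$R=N_{Y/\PP V}(-1),\qquad R_y=V/\widehat T_yY,\qquad
c_1(R)=K_Y+(p+1)h.$$
The bundle $R$ is globally generated. Its first Chern class is non-zero,
since $Y$ is not linear.

Let $\psi:S^2V\to N_{X/\PP^N,x}$ be the second fundamental form, and
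write $\psi(v)=\psi(v,v)$. It vanishes on $Y$. A hyperplane $H$ tangent
at $x$ gives a quadratic form $q_H=H\circ\psi$. We use the same letter
for a point of $\PP V$ and a vector representing it, and we put
$$\Pi_y=\psi(y,V)\quad(y\in Y),\qquad
\rho=\dim\psi(v,V)\quad(v\in V\text{ general}).$$
The union of the tangent spaces of $X$ has dimension $n+\rho$. If
$\rho<n$ it equals $SX$, by~\cite{FH}. Thus~\eqref{eq:BL} gives
\begin{equation} \label{eq:BLX}
H^{2j}(X;\ZZ)=\ZZ h^j\qquad\text{for } 2j\le n-\rho.
\end{equation}

Let $\tau:H^{j}(X;\QQ)\to H^{j-2}(Y;\QQ)$ be integration along the lines
through $x$. On the universal line over $Y$, the hyperplane classes of
$X$ and $Y$ differ by the section contracted to $x$. Hence $\tau(h)=1$,
and $\tau(h\gamma)=h\tau(\gamma)$ when $\deg\gamma>0$. By the
Riemann--Roch computation of Araujo and Castravet~\cite{AC},
\begin{equation} \label{eq:AC}
\begin{aligned}
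c_1(Y)&=\tau(\ch_2T_X)+\tfrac p2\,h,\\
\ch_2T_Y&\in\tau(\ch_3T_X)+\QQ\,h\,\tau(\ch_2T_X)+\QQ\,h^2.
\end{aligned}
\end{equation}

\begin{lem} \label{l:equations}
Let $y\in Y$, and let $\ell\subset X$ be the corresponding line.
\begin{enumerate}
\item The span of the spaces $\widehat T_{x'}X$, $x'\in\ell$, taken
  modulo $\widehat T_xX$, is $\Pi_y$.
\item $\dim\Pi_y\le m$, with equality if and only if
  $N_{X/\PP^N}|_\ell$ is a sum of copies of $\OO(1)$ and $\OO(2)$.
\item If $\dim\Pi_y\ge m-1$, there is a cubic form $C$ vanishing on $Y$
  such that $Y=\{\psi=C=0\}$ near $y$.
\end{enumerate}
\end{lem}

\begin{proof}
As $\ell$ is free, $\widehat TX|_\ell\cong\OO^{m+k+1}\oplus\OO(-1)^m$.
The span of the fibers of this subbundle of $\OO^{N+1}$ is therefore
determined by its first order variation at $x$. This gives~(1).

The quotient bundle is $N_{X/\PP^N}(-1)|_\ell=\bigoplus\OO(a_j)$, with
$a_j\ge0$ and $\sum a_j=m$. Since $H^1(\widehat TX|_\ell)=0$, the space
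$V$ maps onto the $m$-dimensional space of its sections vanishing at
$x$. Write $X$ near $x$ as the graph of $F_2+F_3+\cdots$, where $F_t$ is
homogeneous of degree $t$ and $F_2=\psi$. All the $F_t$ vanish on $Y$.
Up to sign, the section defined by $w\in V$ has Taylor series
$\sum_t s^{t-1}dF_t(y)(w)$. So the rank of $dF_2(y)$ is the number of
positive $a_j$, which gives~(2). If this number is at least $m-1$, then
all $a_j\le2$, and $(dF_2(y),dF_3(y))$ has rank $m=\codim Y$. This
gives~(3).
\end{proof}

Consider chains $x_1\in\ell_1\ni x'\in\ell_2\ni x_2$ of two free lines.
The space of pointed free lines is smooth over $X$ with irreducible
general fiber, so these chains form an irreducible family. Let
$\mathcal H\subset X\times X$ be the closure of the set of pairs
$(x_1,x_2)$. The next lemma is a form of a result of Hwang and
Kebekus~\cite{HK}.

\begin{lem} \label{l:chains}
The codimension of $\mathcal H$ in $X\times X$ equals that of $SY$ in
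$\PP V$. If $X$ is conic-connected then $SY=\PP V$.
\end{lem}

\begin{proof}
Take a general chain, with middle point $x$ and lines $y_1,y_2\in Y$.
The sections of $T_X|_{\ell_j}$ that vanish at $x_j$ take at $x$ exactly
the values in $\widehat T_{y_j}Y$. Hence the differential of the map to
$X\times X$ has cokernel
$$H^1\bigl(\ell_1\cup\ell_2,T_X(-x_1-x_2)\bigr)=
V/(\widehat T_{y_1}Y+\widehat T_{y_2}Y).$$
Terracini's lemma gives the first assertion. A conic has anticanonical
degree $n+k+2>n+1$. By bend-and-break, a conic through two general
points degenerates to a chain of two lines joining them. These lines are
free, so $\mathcal H=X\times X$.
\end{proof}

\section{Proof of Theorem~\ref{mt:barth}} \label{S:barth}

In this section cohomology has complex coefficients. Let $P$ be a
projective manifold of dimension $q$ with an ample class $H$. The
Hodge--Riemann relations define a Hermitian norm on primitive
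cohomology. Different Hodge types are orthogonal, and
$\|\gamma\|^2=|\int_P\gamma\bar\gamma H^{q-\deg\gamma}|$ for $\gamma$ of
pure type.

\begin{lem} \label{l:cycle}
Suppose that $H$ is ample and globally generated. Let $Z\subset P$ be a
submanifold of dimension $i$, with $1\le i\le q/2$, such that
$\mathcal I_Z\otimes H$ is globally generated. If
$\gamma_1,\dots,\gamma_r\in H^{2i}(P)$ are orthonormal primitive classes,
then
$$\sum_{s}\Bigl|\int_Z\gamma_s\Bigr|^2\le
\int_Zc_i(N_{Z/P}^*\otimes H).$$
\end{lem}

\begin{proof}
Write $[Z]=H^{q-2i}z$ and $z=z_0+Hz'$ with $z_0$ primitive. By Bessel's
inequality it suffices to bound $\|z_0\|^2$. Put $N=N_{Z/P}$.

Let $P'$ be the intersection of $q-2i$ general members of
$|\mathcal I_Z\otimes H|$. Their differentials are general sections of
the bundle $N^*\otimes H$ of rank $q-i$. Such sections become dependent
in codimension $i+1$, hence nowhere on $Z$. So $P'$ and the intermediate
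intersections are smooth, and $\dim P'=2i$. The real $(i,i)$-class
$v=[Z]-z|_{P'}$ on $P'$ is orthogonal to all classes coming from $P$. By
the Lefschetz hyperplane theorem it is primitive, so $(-1)^iv^2\ge0$.
Therefore
$$(-1)^i\int_PH^{q-2i}z^2\le\int_Zc_i(N^*_{Z/P'})
=\int_Z\frac{c(N^*)}{(1-H)^{q-2i}}.$$
The same argument applies to the intersection of $Z$ with a general
member of $|H|$, whose class is $H^{q-2i+2}z'$. It gives
$$(-1)^{i-1}\int_PH^{q-2i+2}z'^2\le
\int_Z\frac{H\,c(N^*)}{(1-H)^{q-2i+1}}.$$
The left sides add up to $\|z_0\|^2$. The right sides add up to
$$\int_Z\frac{c(N^*)}{(1-H)^{q-2i+1}}=\int_Zc_i(N^*\otimes H).\qedhere$$
\end{proof}

\subsection{The double point manifold} \label{sb:double}
Let $Y\subset\PP^M$ be any connected manifold of dimension $p$ and
degree $d$. Let $\widetilde Y$ be the blowup of $Y\times Y$ along the
diagonal, with exceptional divisor $E$. For $\alpha\in H^*(Y)$ let
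$\alpha_1,\alpha_2$ be its two pullbacks. The secant and tangent lines
of $Y$ form a $\PP^1$-bundle $\widetilde S=\PP(\mathcal L)\to\widetilde
Y$, where
$$0\to\OO(-h_1)\to\mathcal L\to\OO(E-h_2)\to0.$$
Let $\sigma:\widetilde S\to\PP^M$ be the natural map, and let $\zeta$ be
the pullback of the hyperplane class. The pushforward of $\zeta^{l+1}$
to $\widetilde Y$ is $\sum_{a+b=l}h_1^a(h_2-E)^b$. Since
$\alpha_1-\alpha_2$ vanishes on $E$,
\begin{equation} \label{eq:push}
(\alpha_1-\alpha_2)\zeta^{l+1}\ \text{ pushes forward to }\
(\alpha_1-\alpha_2)\Phi_l,\qquad\Phi_l=\sum_{a+b=l}h_1^ah_2^b.
\end{equation}

Let $\Lambda\subset\PP^M$ be a linear space disjoint from $Y$. On
$\sigma^{-1}(\Lambda)$ we have
$\mathcal L=\OO(-\zeta)\oplus\OO(-h_j)$ for $j=1,2$. Thus
\begin{equation} \label{eq:onD}
h_1=h_2=:h\quad\text{and}\quad\zeta=h-E\qquad\text{on }\sigma^{-1}(\Lambda).
\end{equation}
We define $D_i=\sigma^{-1}(\Lambda)$ for a general $\Lambda$ of
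codimension $2p-i+1$. By Bertini's theorem it is empty or smooth of pure
dimension $i$. For $i\le p/2$ no tangent space of $Y$ meets $\Lambda$ in
a line, since this is a condition of codimension $2(p-i+2)>p$. So
$p_1:D_i\to Y$ is finite and $h$ is ample on $D_i$.

\begin{lem} \label{l:beta}
Let $1\le i\le p/2$, let $\alpha,\alpha'\in H^i(Y)$ be primitive, and
put $\beta=(\alpha_1-\alpha_2)|_{D_i}$. Then $h\beta=0$, and
$$\int_{D_i}\beta\,\alpha'_1=-\int_{D_i}\beta\,\alpha'_2
=d\int_Y\alpha\alpha'h^{p-i}.$$
\end{lem}

\begin{proof}
Since $h^{p-i+1}\alpha=0$,
$$(\alpha_1-\alpha_2)\Phi_{2p-i}=
\alpha_1h_1^{p-i}h_2^p-\alpha_2h_1^ph_2^{p-i}.$$
Together with~\eqref{eq:push} this gives the two integrals. The right
side is killed by $h_1$. So $h\beta$ is orthogonal to the image $I$ of
$H^*(\widetilde Y)\to H^*(D_i)$.

By~\eqref{eq:onD}, $I$ is also the image of $H^*(\widetilde S)$. The
total space of the family of all the $\sigma^{-1}(\Lambda)$ is a
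Grassmann bundle over $\widetilde S$, and its cohomology again has image
$I$. By Deligne's invariant cycle and semisimplicity
theorems~\cite[\S4]{De}, $I$ is the space of monodromy invariants and
the intersection pairing on $I$ is non-degenerate. As $h\beta\in I$, we
get $h\beta=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mt:barth}]
Choose an orthonormal basis $\alpha^1,\dots,\alpha^r$ of the primitive
part of $H^i(Y)$, consisting of classes of pure type. Here
$r=b_i-b_{i-2}$. By Lemma~\ref{l:beta} the corresponding classes
$\beta^s$ on $D_i$ are primitive and orthogonal, with
$\|\beta^s\|^2=2d$. In particular $r=0$ if $D_i$ is empty.

Let $P=D_i\times Y$, polarized by the sum $H$ of the two classes $h$.
Let $Z\subset P$ be the graph of $p_1$. The diagonal of
$\PP^M\times\PP^M$ is cut out by bilinear forms, so
$\mathcal I_Z\otimes H$ is globally generated. Also
$N^*_{Z/P}\otimes H=p_1^*(\Omega_Y(2))$. The classes
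$\gamma_s=\bar\beta^s\otimes\alpha^s\in H^{2i}(P)$ are killed by
$H^{p-i+1}$, so they are primitive. They are orthogonal, and
$$\|\gamma_s\|^2=2d,\qquad\Bigl|\int_Z\gamma_s\Bigr|=d.$$
Applying Lemma~\ref{l:cycle} to the components of $P$ and adding the
bounds for $\|z_0\|^2$, we obtain
$r\,d^2/(2d)\le\int_{D_i}p_1^*c_i(\Omega_Y(2))$.
\end{proof}

\section{From small dual to Chern character identities}
\label{S:conormal}

We return to the notation of~\S\ref{S:basic}. In this section and the
next we assume that $k=2$ and $m\ge4$. Thus $n=2m+2$ and $p=m+1$.

Let $\mathcal P=\{(x,H)\mid H\text{ is tangent to }X\text{ at }x\}$ be
the conormal variety. It is a projective bundle over $X$, and
$\Pic\mathcal P=\ZZ h\oplus\ZZ\xi$, where $\xi$ is the hyperplane class
of $(\PP^N)^*$. Let $\pi:\mathcal P\to B$ be the Stein factorization of
$\mathcal P\to X^*$. Its general fiber is a plane in $X$. Let
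$B^\circ\subset B$ be the open set over which the fibers have dimension
$2$, and put $\mathcal P^\circ=\pi^{-1}(B^\circ)$.

\begin{lem} \label{l:conormal}
\begin{enumerate}
\item $B\setminus B^\circ$ has codimension at least $3$, and
  $\mathcal P\setminus\mathcal P^\circ$ has codimension at least $2$.
\item $B^\circ$ is smooth, $\Pic B^\circ=\ZZ\xi$, and
  $\mathcal P^\circ=\PP(\mathcal V)$ for a subbundle
  $\mathcal V\subset\OO^{N+1}$ of rank $3$.
\item If $(x,H)\in\mathcal P^\circ$ lies on the fiber $L$, then
  $\ker q_H=T_xL$.
\end{enumerate}
\end{lem}

\begin{proof}
A prime divisor of $\mathcal P$ that misses a general fiber has class
$a\xi$. It is therefore the preimage of a divisor of $B$. So no divisor
is mapped to a subset of codimension $\ge2$, and (1) follows by counting
dimensions. Fujita's criterion for equidimensional
scrolls~\cite[Lemma~2.12]{Fj} shows that $B^\circ$ is smooth and that
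$\pi$ is a linear $\PP^2$-bundle over it. Since
$\Pic\mathcal P^\circ=\Pic\mathcal P$, we get~(2).

The kernel of the differential of $\mathcal P\to(\PP^N)^*$ at $(x,H)$ is
$\ker q_H$. Hence $\ker q_H/T_xL$ is the kernel $U$ of the differential
of $B\to(\PP^N)^*$, which does not depend on $x\in L$. The forms $q_H$
give an isomorphism $N'\cong N'^*(1)$, where
$N'=N_{L/X}/(U\otimes\OO_L)$. So the rank of $N'$ is twice its degree.
The degree is $m$ and the rank is $2m-\dim U$, so $U=0$.
\end{proof}

The next proof uses Ein's isomorphism $N_{L/X}\cong
N^*_{L/X}(1)$~\cite{E1} in families. A related computation, for smooth
$X^*$, appears in Fedorov's paper~\cite{Fe}, and we dispose of the case
$\lambda=0$ as he does.

\begin{prop} \label{p:rho}
We have $\rho\ge n-5$.
\end{prop}

\begin{proof}
Suppose not. By~\eqref{eq:BLX}, for $j\le3$ the $j$-th power sum of the
Chern roots of $N_{X/\PP^N}(-1)$ is $a_jh^j$ with $a_j\in\ZZ$. Here
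$a_1=m$. Newton's formulas give $a_2\equiv a_1\pmod 2$ and
$a_3\equiv a_1\pmod 3$. Hence
$$b=\tfrac12(a_2+m)\qquad\text{and}\qquad
\lambda=\tfrac16(2a_3+3a_2+m)$$
are integers. We have $\ch_2T_X=\frac12(3-a_2)h^2$, so~\eqref{eq:AC}
gives $c_1(R)=bh$. In particular $b>0$.

On $\mathcal P^\circ$ the bundle $\widehat TX/\mathcal V$ has rank $2m$.
By Lemma~\ref{l:conormal} it carries a non-degenerate quadratic form
with values in $\OO(t)$, where $t=\xi-h$. Its Chern roots are therefore
symmetric about $t/2$, and their power sums satisfy
$$P_1=mt,\qquad 2P_3-3tP_2+mt^3=0.$$
Moreover $P_j=-a_jh^j-v_j$, where the $v_j$ are the power sums of
$\mathcal V$. The first equation gives $v_1=-m\xi$.

Restrict to the preimage of a general complete intersection surface
$T\subset B^\circ$ of high degree. The second equation becomes
$$\lambda h^3=b\,h^2\xi-\tfrac12h\,(v_2+m\xi^2).$$
Compare this with the relation $h^3=m\,h^2\xi-h\,c_2(\mathcal V)$ of the
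projective bundle, using $v_2=m^2\xi^2-2c_2(\mathcal V)$. We find that
$b=\lambda m$ and that $(\lambda+1)c_2(\mathcal V)=\frac12m(m+1)\xi^2$
on $T$. Thus $\lambda\ge1$, and
\begin{equation} \label{eq:v2}
v_2\ge\tfrac12m(m-1)\,\xi^2\quad\text{on } T.
\end{equation}

Consider the Harder--Narasimhan filtration of $\mathcal V^*$ with
respect to $\xi$. Let its factors have ranks $r_j$ and first Chern
classes $r_j\mu_j\xi$. The restriction theorem and Bogomolov's
inequality~\cite[Theorems~7.1.1 and~3.4.1]{HL} give
$v_2\le\sum r_j\mu_j^2\,\xi^2$ on $T$.

A non-zero map $\OO(\mu\xi)\to\mathcal V^*$ gives an effective divisor
of class $h-\mu\xi$ on $\mathcal P$. Restricting it to a general fiber
of $\mathcal P\to X$ shows that $\mu\le0$. So $r_1\ge2$. If $r_1=3$, then
$\sum r_j\mu_j^2=m^2/3$. If $r_1=2$, then $\mu_2$ is an integer with
$0\le\mu_2<m/3$, since $\mathcal V^*$ is globally generated. If $\mu_2$
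were $0$, the last factor would be trivial and all the planes $L$ would
pass through one point. Then $X^*$, and hence $X$, would be linear. So
$\mu_2\ge1$, and
$$\sum r_j\mu_j^2=\tfrac12(m-\mu_2)^2+\mu_2^2\le\tfrac12(m-1)^2+1.$$
For $m\ge4$ both cases contradict~\eqref{eq:v2}.
\end{proof}

\begin{prop} \label{p:scroll}
The class $c_m(R^*(1))$ is the class of a line in $Y$. Suppose that
$c_1(R)=bh$ and $\ch_2R\in\QQ h^2$ in $H^*(Y;\QQ)$. Then $b$ is an
integer and
$$m\ \text{ divides }\ b\int_Zh^2\qquad
\text{for every } Z\in H_4(Y;\ZZ).$$
\end{prop}

\begin{proof}
By Lemma~\ref{l:conormal}, a general pencil of hyperplanes tangent at
$x$ lies in $\mathcal P^\circ$. For each member $H$ of the pencil,
$\PP(\ker q_H)$ is a line in $Y$. It is the zero scheme of the section
$y\mapsto q_H(y,\cdot)$ of $R^*(1)$. This proves the first assertion,
and shows that $b\in\ZZ$.

The kernels form a subbundle $\mathcal K\subset V\otimes\OO_{\PP^1}$ of
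rank $2$. The quotient $\mathcal M$ satisfies $\mathcal M\cong\mathcal
M^*(1)$, so it has degree $m$. On the ruled surface
$F=\PP(\mathcal K)\to Y$ we thus have $h^2=m$, $h\xi=1$ and $\xi^2=0$.

If $y\in\PP(\ker q_H)$, then $q_H$ vanishes on $Y$ and is singular at
$y$, so it vanishes on $\widehat T_yY$. Hence $\widehat TY/\mathcal K$
is an isotropic subbundle of $\mathcal M$ of half its rank, with
quotient $R$. This gives an exact sequence
$$0\to R^*(\xi)\to\mathcal M\to R\to0$$
on $F$. Since $\ch_2\mathcal M=0$, we get
$2\int_F\ch_2R=\int_Fc_1(R)\,\xi=b$. Therefore $2\ch_2R=\frac bm h^2$.
Finally, $2\ch_2R=c_1(R)^2-2c_2(R)$ is an integral class.
\end{proof}

\section{Degree estimates} \label{S:degree}

We apply the constructions of~\S\ref{sb:double} to the manifold of lines
$Y\subset\PP V=\PP^{2p-1}$. Put $c=\codim SY$. A general fiber of
$\sigma:\widetilde S\to SY$ is smooth of dimension $c+2$, and $h$ is
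ample on it. When $c=0$ this fiber is $D_2$.

\begin{lem} \label{l:entry}
Let $D$ be a component of a general fiber of $\sigma$. Then $D$ is
preserved by the exchange of the two points. If $c_1(R)=bh$, then
$K_D=(2b-m-3)h$ and $2b-m\ge1-c$.
\end{lem}

\begin{proof}
On $D$ we have $\zeta=0$, so $E=h$ by~\eqref{eq:onD}. Thus $D$ meets
$E$. Since $E$ is fixed pointwise by the exchange, $D$ is invariant. The
projection from the point $\sigma(D)$ factors through the quotient of
$D$ by the exchange, so $\int_Dh^{c+2}$ is even.

We have $K_{\widetilde S}=(K_Y)_1+(K_Y)_2+(p-2)E+h_1+h_2-2\zeta$ and
$K_Y=(b-p-1)h$. This gives the formula for $K_D$. Since $(D,h)$ has even
degree it is not a linear space, and the Kobayashi--Ochiai theorem gives
$m+3-2b\le\dim D=c+2$.
\end{proof}

For the rest of this section assume that $\dim\Pi_y\ge m-1$ for general
$y\in Y$. Fix a cubic $C$ as in Lemma~\ref{l:equations}. Then
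$Y=\{\psi=C=0\}$ near every point of a dense open subset of $Y$. Let
$\rho_0=\dim\psi(v,V)$ for a general $v\in SY$.

\begin{lem} \label{l:lower}
If $c_1(R)=bh$ with $3\le b\le p$, then $\deg Y\ge2^{b-2}$.
\end{lem}

\begin{proof}
Let $y\in Y$ be general and $\mathbb T=\PP(\widehat T_yY)$. The lines of
$Y$ through $y$ are free, of anticanonical degree $p+1-b$. So they sweep
out a set of dimension at most $p-b$. The set
$\mathcal C=\mathbb T\cap\{\psi=0\}$ is a cone with vertex $y$, and it
contains $\mathbb T\cap Y$. Since $C|_{\mathbb T}$ is singular at $y$,
the lines of $\mathcal C$ through $y$ on which $C$ vanishes are defined
by two equations. These lines lie in $Y$. Hence
$\dim\mathcal C\le p-b+2$.

Cut $Y$ by $p-b+2$ general hyperplanes through $y$. The result has
dimension $b-2$ and meets $\mathbb T$ only at $y$. Now cut it by $b-2$
general hyperplanes containing $\mathbb T$. We obtain a finite scheme of
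length $\deg Y$. Each of the last $b-2$ equations vanishes to order at
least two at $y$, so the length at $y$ is at least $2^{b-2}$.
\end{proof}

\begin{lem} \label{l:upper}
For $i=2,4$ we have $\int_{D_i}h^i\le3^{n-2-\rho_0}(2n)^{i-2}$.
\end{lem}

\begin{proof}
We may assume that $D_i\ne\emptyset$. Here $\dim\Lambda=i-2$. Let
$A\subset V$ be an affine subspace of dimension $i-2$ representing a
general affine chart of $\Lambda$. A dense open subset of $D_i$ is
identified with an open subset of the set of $(v,y)\in A\times V$
satisfying
\begin{equation} \label{eq:system}
\psi(v)=2\psi(v,y),\qquad\psi(y)=0,\qquad C(y)=C(v-y)=0.
\end{equation}
The two points of the pair are $y$ and $v-y$. Imposing $i$ general
linear equations on $y$ cuts out $\int_{D_i}h^i$ points of this open
set, transversally.

Take these $i$ equations, together with $\rho_0$ general components of
the first equation in~\eqref{eq:system}. They have independent
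differentials at our points, so near these points they define a manifold
of dimension $n-2-\rho_0$. Add $n-2-\rho_0$ general linear combinations
of all the equations~\eqref{eq:system}. Our points are then isolated
solutions. The three groups of equations have bidegrees at most $(0,1)$,
$(2,1)$ and $(3,3)$ in $(v,y)$. By B\'ezout's theorem in
$\PP^{i-2}\times\PP^n$, the number of isolated solutions is at most the
coefficient of $s^{i-2}$ in $(2s+1)^{\rho_0}(3s+3)^{n-2-\rho_0}$.
\end{proof}

\begin{prop} \label{p:H4}
Suppose that $m\ge3000$, that $\rho_0\ge n-13$, and that $c_1(R)=bh$
with $(m-1)/2\le b\le m$. Then $H^4(Y;\QQ)=\QQ h^2$.
\end{prop}

\begin{proof}
The bundle $\Omega_Y(2)$ is globally generated, with first Chern class
$(m+b)h$. So $c_1^i-c_i$ is non-negative on effective
cycles~\cite[Example~12.1.7]{Fu}. For $i=2,4$, Theorem~\ref{mt:barth}
and Lemmas~\ref{l:lower} and~\ref{l:upper} give
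$$2^{(m-5)/2}\bigl(b_i(Y)-b_{i-2}(Y)\bigr)\le
2\,(2m)^4\cdot3^{11}(4m+4)^2.$$
The right side is smaller than $2^{(m-5)/2}$. Hence $b_4(Y)=b_2(Y)=1$.
\end{proof}

\section{Proof of Theorem~\ref{mt:class}} \label{S:proof}

We have $m>n/4\ge3000$. By Lemmas~\ref{l:equations} and~\ref{l:chains},
each of the hypotheses (a) and (b) implies
\begin{equation} \label{eq:star} \tag{$*$}
SY=\PP V,\quad\text{or}\quad\dim\Pi_y=m\ \text{ for general } y\in Y.
\end{equation}
We first show that if $k=2$, $m\ge3000$ and \eqref{eq:star} holds, then
$Y$ is the Segre variety $\PP^1\times\PP^m$.

Let $y_1,y_2\in Y$ be general. Put $v=y_1+y_2$ and
$\rho'=\dim(\Pi_{y_1}+\Pi_{y_2})$. Since
$\psi(y_j,\widehat T_{y_j}Y)=0$, we have
$$\psi(v,\widehat T_{y_1}Y)=
\psi(y_2,\widehat T_{y_1}Y+\widehat T_{y_2}Y).$$
By Terracini's lemma this space has codimension at most $c=\codim SY$ in
$\Pi_{y_2}$. The same holds with the indices exchanged, so
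\begin{equation} \label{eq:ranks}
\rho'-2c\le\rho_0\le\rho'.
\end{equation}

\subsection{The case $SY=\PP V$}
Here $\rho=\rho_0=\rho'$. The vector $\psi(y_1,y_2)=\frac12\psi(v)$ is
non-zero and lies in $\Pi_{y_1}\cap\Pi_{y_2}$. With
Proposition~\ref{p:rho} we get
$$2m-3\le\rho\le2\dim\Pi_{y_1}-1\le2m-1.$$
Thus $\dim\Pi_{y_1}\ge m-1$, and all the results of~\S\ref{S:degree}
apply.

\subsubsection*{Step 1. Either $Y=\PP^1\times\PP^m$, or $c_1(R)$ is a
multiple of $h$}
If $\rho\le2m-2=n-4$, the second alternative holds by~\eqref{eq:BLX}
and~\eqref{eq:AC}.

Suppose that $\rho=2m-1$. Then
$\{w\in V\mid\psi(v,w)\in\CC\psi(v)\}$ has dimension $4$, and defines a
$\PP^3$ through $v$. Whenever $v=y+y'$ with $y,y'\in Y$, we have
$\psi(v,y)=\frac12\psi(v)$. So the image of $D_2=\sigma^{-1}(v)$ in $Y$
lies in a quadric surface $Q\subset\PP^3$ with $v\notin Q$. By
Lemma~\ref{l:entry}, the image of any component of $D_2$ is a surface
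whose span contains $v$, so it is not a plane. Hence $Q$ is irreducible
and contained in $Y$. A line through $v$ meets $Q$ in a scheme of length
two, so $D_2\to Q$ is bijective and $D_2$ is connected.

Since $Q$ contains $y_1$ and $y_2$, the manifold $Y$ is conic-connected.
It is also linearly normal, by the following argument
(compare~\cite{Ru}). If $Y$ were an isomorphic projection of a
non-degenerate $Y'$ in a larger space, then $SY'\to\PP V$ would be
finite of degree at least $2$, and $D_2$ would be disconnected.

Ionescu and Russo~\cite[Theorem~2.2]{IR1} proved that a linearly normal
conic-connected manifold either has Picard group $\ZZ h$, or is one of
the following:
\begin{itemize}
\item the image of $\PP^p$ by the quadrics through a possibly empty
  linear subspace of codimension at least $2$;
\item a hyperplane section of a Segre variety $\PP^a\times\PP^{a'}$ with
  $a,a'\ge2$;
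\item a Segre variety $\PP^a\times\PP^{a'}$.
\end{itemize}
In dimension $p$, all of these span a space of dimension at least $2p$,
except $\PP^1\times\PP^{p-1}$. As $Y\subset\PP^{2p-1}$, this proves the
claim.

\subsubsection*{Step 2. The equality $c_1(R)=bh$ is impossible}
Put $e=2b-m$. Let $D$ be a component of $D_2$, and put
$\delta=\int_Dh^2$. Lemma~\ref{l:entry} gives $e\ge1$ and $K_D=(e-3)h$.
Lemma~\ref{l:upper} gives $\delta\le27$.

A general curve in $|h|$ on $D$ is birational to its image in $Y\times
Y$, which has degree $2\delta\le54$ in the Segre embedding. Its genus
$g$ is thus at most $\binom{53}2=1378$. By adjunction
$2g-2=(e-2)\delta$, so
$$0<e\delta\le2808<m.$$
In particular $m/2<b<m$, and Proposition~\ref{p:H4} gives
$H^4(Y;\QQ)=\QQ h^2$. By Proposition~\ref{p:scroll}, $m$ divides
$b\delta$. Then $m$ divides $2b\delta-m\delta=e\delta$, a contradiction.

\subsection{The case $SY\ne\PP V$}
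We show that this case does not occur. By~\eqref{eq:star},
$\dim\Pi_y=m$ for general $y$. By~\eqref{eq:BL} we have
$H^2(Y;\ZZ)=\ZZ h$. So $c_1(R)=bh$ with $b>0$.

\subsubsection*{Step 1. $b<m$, and $\ch_2R\notin\QQ h^2$}
The sections $q_H(y,\cdot)$ generate $R^*(1)$ at a general point, and
$c_1(R^*(1))=(m-b)h$. If $b\ge m$, then $m$ general sections trivialize
$R^*(1)$. This contradicts the first assertion of
Proposition~\ref{p:scroll}. So $0<b<m$.

A vector outside $SY$ lies in no $\widehat T_yY$, so it defines a
nowhere vanishing section of $R$. Dually we get a surjection
$R^*(1)\to\OO(1)$. If $\mathcal E$ is its kernel, then
$h\,c_{m-1}(\mathcal E)=c_m(R^*(1))$ is the class of a line. Thus
$c_{m-1}(\mathcal E)$ is dual to a class $Z\in H_4(Y;\ZZ)$ with
$\int_Zh^2=1$. Since $m$ does not divide $b$,
Proposition~\ref{p:scroll} shows that $\ch_2R\notin\QQ h^2$.

It follows from~\eqref{eq:BL} that $c\le2$. Lemma~\ref{l:entry} then
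gives $b\ge(m-1)/2$.

\subsubsection*{Step 2. $\rho'\ge n-9$}
There is a non-zero primitive class $\alpha\in H^6(X;\QQ)$. Otherwise
$H^6(X;\QQ)=hH^4(X;\QQ)$, so $\tau(\ch_3T_X)\in hH^2(Y;\QQ)=\QQ h^2$, and
\eqref{eq:AC} would contradict Step~1.

Suppose that $\rho'\le n-10$, and put $l=2n-10$. By
Lemma~\ref{l:equations}(1), for general $(x_1,x_2)\in\mathcal H$,
$$\dim(\widehat T_{x_1}X+\widehat T_{x_2}X)\le n+1+\rho'\le l+1.$$
By Terracini's computation, the secant lines $\overline{x_1x_2}$ with
$(x_1,x_2)\in\mathcal H$ sweep out a variety of dimension at most $l$.
Apply~\eqref{eq:push} to $X$, over the strict transform of $\mathcal H$.
It gives
\begin{equation} \label{eq:H}
(\alpha\otimes1-1\otimes\alpha)\,\Phi_l\,[\mathcal H]=0
\quad\text{in }H^*(X\times X;\QQ).
\end{equation}
The variety $\mathcal H$ is symmetric, and it has codimension $c\le2$ by
Lemma~\ref{l:chains}. Since $b_1(X)=0$ and $b_2(X)=1$, we can write
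$$(h_1+h_2)^{2-c}[\mathcal H]=G(h_1,h_2)+\eta\otimes1+1\otimes\eta,$$
where $\eta\in H^4(X;\QQ)$ is primitive and $G$ is a non-zero quadratic
form with non-negative coefficients.

Multiply~\eqref{eq:H} by $(h_1+h_2)^{2-c}$, and use the Lefschetz
decomposition in both factors. If $\eta\ne0$, the component in
$\QQ[h]\alpha\otimes\QQ[h]\eta$ is
$h^{n-6}\alpha\otimes h^{n-4}\eta$. If $\eta=0$, the component in
$\QQ[h]\alpha\otimes h^n$ is $G(1,1)\,h^{n-8}\alpha\otimes h^n$. In
either case it is non-zero by the hard Lefschetz theorem, a
contradiction.

\subsubsection*{Step 3. Conclusion}
By~\eqref{eq:ranks} and Step~2 we have $\rho_0\ge n-13$. So
Proposition~\ref{p:H4} applies and gives $H^4(Y;\QQ)=\QQ h^2$. This
contradicts Step~1.

\subsection{End of the proof}
Suppose that $k=2$. We have shown that $Y\subset\PP V$ is the Segre
variety $\PP^1\times\PP^m$. This is the variety of lines through a point
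of $Gr(m+3,2)$. By Mok's theorem~\cite{Mo}, a Fano manifold of Picard
number one whose variety of minimal rational tangents at a general point
is projectively equivalent to that of an irreducible Hermitian symmetric
space is isomorphic to that space. So $X\cong Gr(m+3,2)$, and $h$ is the
Pl\"ucker class. A quadric containing $\PP^1\times\PP^m$ is the tensor
product of the area form on $\CC^2$ with a skew form on $\CC^{m+1}$. For
general $H$ the form $q_H$ has corank $2$, so the skew form has corank
$1$. Hence $m+3$ is odd.

Suppose now that $k\ge3$. A general hyperplane section of $X$ has
$b_2=1$, defect $k-1$ and the same $m$. Its manifold of lines is a
general hyperplane section of $Y$. Condition~\eqref{eq:star} passes to
it. For the second alternative this follows from
Lemma~\ref{l:equations}(2), since the normal bundle is obtained by
restriction. For the first, the secant lines of $Y$ through a general
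$v$ form a $k$-dimensional family, and a general hyperplane through $v$
contains some of them.

After $k-2$ steps we reach defect $2$. Therefore $\PP^1\times\PP^m$ is a
hyperplane section of a manifold of dimension $m+2$ in $\PP^{2m+2}$.
Such a manifold has $b_2=1$ by~\eqref{eq:BL}. This contradicts the
Lefschetz hyperplane theorem, and Theorem~\ref{mt:class} is proved.
\qed

\section{Discussion and questions} \label{S:discussion}

\subsection{Defect one}
When $k=1$, the kernels in a pencil of the forms $q_H$ trace out a curve
in $Y$ rather than a surface, so Proposition~\ref{p:scroll} has no
direct analogue. Is a manifold of large dimension with $b_2=1$ and
defect one necessarily a hyperplane section of $Gr(2l+1,2)$?

\subsection{Small dimensions}
The estimates of~\S\ref{S:degree} are crude, and the bound in
Theorem~\ref{mt:class} can certainly be lowered. A complete
classification will probably need more than the geometry of $Y$.
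Consider, for instance, a general linear section of codimension $7$ of
the join of two copies of $Gr(5,2)$. It is a smooth sixfold in
$\PP^{12}$, cut out by ten quadrics, and a general linear combination of
these is a cone with vertex on the sixfold. In these respects it looks
like the manifold of lines of a $13$-fold of defect one, although it
belongs to no known example.

\subsection{The Barth inequality}
Theorem~\ref{mt:barth} concerns rational cohomology. Is there an
integral or homotopical version, extending Larsen's theorem in the same
way? It would also be useful to know whether $c_i(\Omega_Y(2))$ can be
replaced by a smaller class.

\end{document}
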